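# The sixth moment of $GL(3)$ $L$-functions in the spectral aspect and simultaneous non-vanishing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula with a power saving for the sixth moment of $L(\frac12,F)$, where $F$ runs over the level one cusp forms on $GL(3)$ with large generic archimedean parameters. It confirms the random matrix prediction for this family, including the constant $42$. We also evaluate the second moment of $L(\frac12,F)L(\frac12,F\times g)$ for a fixed $GL(2)$ cusp form $g$, and deduce the simultaneous non-vanishing of three central values.

## 1. Introduction

Non-vanishing theorems for central values usually come from moments. The more $L$-functions one wants to be non-zero at once, the higher the moment one has to evaluate. Li [Li1] and Khan [Kh] treated $GL(3)\times GL(2)$ and $GL(2)$ $L$-functions in this way.

For families on $GL(3)$ in the spectral aspect, Huang, Liu and Xu [HLX] computed the mollified second moment. Maiti and Mallesham [MM] studied the first moment of $L(\frac12,F)L(\frac12,F\times g)$, which is comparable to a third moment. Linn [Lin] evaluated the first moment of the symmetric square, and Blomer and Buttcane [BB] bounded an amplified fourth moment. In the level aspect there is an upper bound for the sixth moment [BBM], and there are simultaneous non-vanishing results for two $L$-functions [MRY], [Pa]. Second moments of Rankin–Selberg $L$-functions against a fixed cusp form, in families ordered by conductor, are evaluated in [Jan], [JNu], [DJN]. To our knowledge, no asymptotic formula for the fourth or the sixth moment was available in the spectral aspect.

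In this paper we evaluate both. Let $\mathcal F$ be the set of cuspidal automorphic representations of $PGL(3)$ over $\mathbb Q$ of level one. The archimedean component of $F\in\mathcal F$ is a subquotient of the representation induced from three characters
$$\chi_j(x)=e(\nu_j\log|x|)\operatorname{sgn}(x)^{\delta_j},\qquad e(x)=e^{2\pi ix}.$$
Put
$$A_F(x)=\prod_{j=1}^3(x-\nu_j)=x^3+A_1x^2+A_2x+A_3 .$$
The $A_j$ are real, and $A_1=0$. As in [BB] and [MM], we consider the generic case $|\nu_j|\asymp T$ for all $j$. This means that $A_2\ll T^2$ and $|A_3|\asymp T^3$.

**Theorem 1.** *There are absolute constants $c,\delta>0$ with the following property. Let $\Omega\subset\mathbb R\times\mathbb R^\times$ be compact with piecewise smooth boundary. For $m=0,1,2,3$,*
$$\sum_{\substack{F\in\mathcal F\\ (A_2/T^2,\,A_3/T^3)\in\Omega}}\frac{|L(\frac12,F)|^{2m}}{L(1,F,\mathrm{Ad})}=c\,T^5\iint_\Omega P_m\big(\log(T^3|x_3|)\big)\,dx_2\,dx_3+O_\Omega(T^{5-\delta}).$$
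*Here $P_0=1$, and $P_1,P_2,P_3$ are polynomials of degrees $1,4,9$ with leading coefficients*
$$1,\qquad \frac{2}{4!},\qquad \frac{42}{9!}\cdot\frac{\zeta(3/2)^2}{\zeta(3)}.$$

The $P_m$ are the polynomials predicted by Keating and Snaith [KS] and by the recipe of [CFKRS]. The constant $42$ was first obtained for Dirichlet $L$-functions averaged over the modulus [CIS], [CLMR].

Theorem 1 follows from a more general formula. Let $\sigma_1,\sigma_2$ be isobaric representations of $GL(3)$ of level one, and write
$$\Sigma=\sigma_1\boxplus\sigma_2=\boxplus_i\,\rho_i|\cdot|^{\alpha_i},$$
where $\rho_i$ is cuspidal on $PGL(d_i)$ and $\alpha_i\in i\mathbb R$. For a set $S$ of indices let $\Sigma_S$ be the corresponding partial sum, and put
$$\alpha_S=\alpha(\Sigma_S)=\sum_{i\in S}d_i\alpha_i,\qquad \xi_S=L(1,\tilde\Sigma_S\times\Sigma_{S^c}).$$
Define
$$P(X)=\sum_{\deg\Sigma_S=3}\xi_S\,\frac{\zeta(\frac32-\alpha_S)\,\zeta(\frac32+\alpha_{S^c})}{\zeta(3-\alpha_S+\alpha_{S^c})}\,X^{\alpha(\sigma_2)-\alpha_S}.$$
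The poles of the individual terms cancel in the sum.

**Theorem 2.** *Let $\varphi$ be smooth and supported in a fixed compact subset of $\mathbb R\times\mathbb R^\times$. Then*
$$\sum_{F\in\mathcal F}\frac{L(\frac12,F\times\sigma_1)\overline{L(\frac12,F\times\sigma_2)}}{L(1,F,\mathrm{Ad})}\varphi\Big(\frac{A_2}{T^2},\frac{A_3}{T^3}\Big)=c\,T^5\iint\varphi(x_2,x_3)P(T^3|x_3|)\,dx_2\,dx_3+O(T^{5-\delta}).$$
*For fixed $\rho_i$ this holds uniformly when $|\alpha_i|\le T^\delta$ and the derivatives of $\varphi$ of order $j\ge 0$ are $O_j(T^{j\delta})$.*

**Remark 1.** The family has about $T^5$ members, of conductor about $T^3$. The analogous estimate for the eighth moment would be subconvex, so the sixth is the last even moment below the convexity barrier. We have not optimised $\delta$.

**Remark 2.** The family contains all archimedean types. The sign of the discriminant of $A_F$ separates tempered principal series from generalised principal series. Our method does not separate spherical forms from the other principal series. For spherical Hecke–Maass forms alone, Theorem 1 gives only the upper bound $O(T^5\log^9T)$ for the sixth moment.

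Taking $\sigma_1=\sigma_2=g\boxplus1$ gives the second moment of the product studied in [MM]. Other choices give the following.

**Corollary 1.** *Let $g$ be a holomorphic or Maass Hecke cusp form for $SL(2,\mathbb Z)$. Let $g'$ be another such form, or a self-dual element of $\mathcal F$. Then there are infinitely many $F\in\mathcal F$ with*
$$L(\tfrac12,F)\,L(\tfrac12,F\times g)\,L(\tfrac12,F\times g')\neq0 .$$

The proof uses no approximate functional equation for the cuspidal terms and no bound for Kloosterman sums. The geometric side of the Kuznetsov formula is a sum over integral matrices $\mathbf g$, so it is unchanged when the test function is multiplied by $e(\mathbf g_{31})$. If the central character is allowed to vary, this operation replaces our family by a much smaller one, and the main terms appear as residues. Together with the functional equation it generates an action of $GL(2,\mathbb Z)$. A Farey dissection for this action removes the average over the central character and produces the factor $\zeta(3/2)^2/\zeta(3)$.

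Several ingredients have antecedents. On $GL(1)$, inserting $e(n)=1$ is the classical route to the mean square of $\zeta$ [Ti, Ch. 7], and the use of Farey fractions recalls Jutila's method [Ju]. Beineke and Bump [BeB] related the main terms of moments to Eisenstein series. Kwan [Kw] derived moment formulae from local functional equations without Kloosterman sums. Our difference operators are those of the Toda chain [KL], and the self-improving upper bound is in the spirit of Heath-Brown [HB].

## 2. Preliminaries

Throughout, $T$ is large and $H=T^{10^{-6}}$. The number $\varepsilon>0$ is arbitrarily small and may change by bounded factors. We assume $|\alpha_i|\le T^\varepsilon$. Put $\|F\|=1+\max|\nu_j|$. A quantity depending on $F$ is *negligible* if it is $O_K((T\|F\|)^{-K})$ for every $K$.

### 2.1. Automorphic forms and their $L$-functions

We use the same letter for an automorphic representation and its archimedean component. We write $F[s]=F\otimes|\det|^s$, and $\omega_F$ for the central character. In level one $\omega_F(z)=e(-A_1\log|z|)$. The analytic conductor is $C(F)\asymp1+\max|A_j|$.

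The archimedean $\gamma$-factors are multiplicative in the inducing characters. We normalise them by
$$\gamma(s,\chi)^{-1}=\int_{\mathbb R^\times}\chi(x)|x|^se(x)\,d^\times x .$$
If $\chi$ has parameter $\nu$, and $x\chi$ denotes the character $x\mapsto x\chi(x)$, then
$$\gamma(0,x\chi)^{-1}=-\nu\,\gamma(0,\chi)^{-1}. \tag{2.1}$$
For unitary generic $F,F'$ we have $|\gamma(\frac12,F\times F')|=1$. In level one,
$$L(s,F\times F')=\gamma(s,F\times F')\,L(1-s,\tilde F\times\tilde F').$$
Put $\gamma(F)=\gamma(\frac12,F)$. We use the convexity bound for Rankin–Selberg $L$-functions, which is unconditional by [Li2].

Let $\mathscr A_d$ be the space of sums $F=\boxplus_{a=1}^r\rho_a[z_a]$ of total degree $d$. Here the $\rho_a$ are cuspidal of level one with trivial central character, and $z_a\in i\mathbb R$. The harmonic measure on $\mathscr A_d$ is
$$dF=\sum_r\frac1{r!}\sum_{\rho_1,\dots,\rho_r}\ \prod_a\frac{|dz_a|}{2\pi L(1,\rho_a,\mathrm{Ad})}\prod_{a\ne b}\frac1{L(1+z_a-z_b,\rho_a\times\tilde\rho_b)}. \tag{2.2}$$
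The space $\mathscr A_0$ is a point. For $d\le3$ the density in (2.2) is $O(\|F\|^\varepsilon)$, except possibly for cusp forms on $GL(3)$ [HL], [HR]. For the latter, [JN, Theorem 9] gives $\sum_{C(F)\le X}L(1,F,\mathrm{Ad})^{-1}\ll X^2$. Adding the Eisenstein series by Weyl's law on $GL(2)$, we get
$$\int_{C(F)\le X,\ |A_1|\le1}dF\ll X^2. \tag{2.3}$$

### 2.2. The Eisenstein series and the polar terms

A *weight* is a symmetric function $h(\chi_1,\chi_2,\chi_3)$ which is entire in $\nu$ and decays rapidly on representations with *bounded exponents*. By these we mean sums of tempered representations twisted by bounded real powers of $|\det|$. Put
$$\mathcal D(h)=\int_{\mathscr A_3}L(\tfrac12,F\times\Sigma)h(F)\,dF,\qquad \mathcal D_+(h)=\int_{\mathscr A_3}L(\tfrac52,F\times\Sigma)h(F[2])\,dF .$$

**Lemma 2.1.** *We have $\mathcal D_+(h)=\mathcal D(h)+\mathcal P_1(h)+\mathcal P_2(h)+\mathcal P_3(h)$, where*
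$$\mathcal P_d(h)=\sum_{\deg\Sigma_S=d}\xi_S\int_{\mathscr A_{3-d}}\frac{L(\frac12,F\times\Sigma_{S^c})}{L(\frac32,\tilde F\times\tilde\Sigma_S)}\,h\big(F\boxplus\tilde\Sigma_S[\tfrac12]\big)\,dF .$$
*Each $\mathcal P_d$ is holomorphic in the $\alpha_i$ near the imaginary axes.*

*Proof.* First let the $\alpha_i$ be distinct. Move the common real part of the $z_a$ from $2$ to $0$. The density (2.2) does not change. The only poles are simple, at $z_a=\frac12-\alpha_i$ with $\rho_a=\tilde\rho_i$.

Cross the line $\Re z_a=\frac12$ by applying the Sokhotski–Plemelj formula in each variable. Two variables cannot have residues at the same pole, because (2.2) then vanishes. So the residues are indexed by sets $S$. The polar factor $L(1,\tilde\Sigma_S\times\Sigma_S)$ cancels the corresponding part of (2.2), and $\xi_S$ is left.

Let $F[s]$, with $0\le s<\frac12$, be the remaining summand. Its interaction with $\tilde\Sigma_S[\frac12]$ in (2.2) is
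$$L(\tfrac12+s,F\times\Sigma_S)^{-1}L(\tfrac32-s,\tilde F\times\tilde\Sigma_S)^{-1}.$$
The first factor cancels against the numerator. The second is holomorphic and polynomially bounded. We may therefore move to $s=0$, which gives the formula.

Finally, $\mathcal P_d$ has at most a simple pole along $\alpha_i=\alpha_j$, and only if $\rho_i=\rho_j$. In that case it is symmetric in $\alpha_i,\alpha_j$, so there is no pole. ∎

The last argument also applies to $P(X)$ and to the similar sums below. We estimate such a sum by Cauchy's formula on a circle of radius $\asymp1/\log T$, in a complex line along which the $\alpha_i$ separate. Thus **we may always estimate as if $\xi_S\ll T^\varepsilon$.**

### 2.3. Test functions

Let $G=GL_3(\mathbb R)$. Let $N$ be the upper unipotent subgroup, with its standard character $\psi$. Let $\mathrm P$ be the stabiliser of the first basis column vector. Let $\mathscr S$ be the space of smooth functions with $f(n\mathbf g)=\bar\psi(n)f(\mathbf g)$ whose right derivatives all decay faster than any power of the norm on $N\backslash G$. These are the $N$-averages of Schwartz functions on $G$.

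Let $F$ be unitary and generic. Integration over $N\backslash \mathrm P$ is an invariant inner product on its Whittaker model, and the restrictions $W|_{\mathrm P}$ include all smooth functions of compact support modulo $N$ [Ja2]. For $f\in\mathscr S$, define $f_F$ in the $\bar\psi$-Whittaker model of $\tilde F$ by
$$\int_{N\backslash G}fW=\int_{N\backslash \mathrm P}f_FW\quad\text{for all }W.$$
The Bessel transform is $\hat f(F)=f_F(1)$, and $\hat f(F[s])$ is the transform of $f|\det|^s$ at $F$.

We write $d\tau$ for Plancherel measure on tempered representations. The Whittaker–Plancherel theorem [BP, §§2.13–2.14] says that
$$f=\int f_\tau\,d\tau,\qquad \|f\|_2^2=\int\|f_\tau\|^2\,d\tau . \tag{2.4}$$
Here $f_\tau$ decays rapidly in $\tau$, with values in a fixed space of tempered Whittaker functions.

Call a symmetric entire function $\mu(\nu_1,\nu_2,\nu_3)$ a *multiplier* if it decays rapidly on every bounded neighbourhood of the set of triples stable under complex conjugation. By [BLZZ, Theorem 2.13], such a $\mu$ defines an operator $\mu\star$ on Schwartz functions on $G$ with $F(\mu\star\phi)=\mu(F)F(\phi)$ for all irreducible admissible $F$. It commutes with translations, and it is continuous by the closed graph theorem.

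**Lemma 2.2.** *If $\mu$ is a multiplier, then $\mu(F)$ and $\omega_F(-1)\mu(F)$ are Bessel transforms of functions in $\mathscr S$.*

*Proof.* Translation by $-1$ multiplies $\hat f$ by $\omega_F(-1)$, so it suffices to treat $\mu$. Choose $u\in C_c^\infty(N\backslash \mathrm P,\bar\psi)$ with $u(1)=1$, and regard it as a distribution on $G$. It is the $N$-average of a distribution of compact support. For any $M$, the latter is a finite sum of right derivatives of functions in $C_c^M(G)$. Hence $f=\mu\star u$ is defined, and it has two properties.

(a) For every $K$, it is a finite sum of right derivatives of continuous functions that decay like the $K$-th power of the norm on $N\backslash G$.

(b) We have $\int fW=\mu(F)\int_{N\backslash \mathrm P}uW$ for every Whittaker function $W$ of $F$.

By (b), $\hat f=\mu$ once we know that $f\in\mathscr S$.

Let $\mathfrak n_\psi=\{X-d\psi(X):X\in\mathfrak n\}$. Then
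$$\mathcal U(\mathfrak g)=\mathfrak n_\psi\,\mathcal U(\mathfrak g)+\mathcal Z(\mathfrak g)\,\mathcal U(\mathfrak p).$$
In the associated graded algebra for the Kazhdan filtration, this says the following: if a matrix has ones on the subdiagonal and zeros below it, its first row is a polynomial in its other entries and its characteristic polynomial (compare [Ja2]).

So for $Y\in\mathcal U(\mathfrak g)$ we can write $(YW)|_{\mathrm P}=\sum_i D_i\big((z_iW)|_{\mathrm P}\big)$, with fixed differential operators $D_i$ on $\mathrm P$ and fixed $z_i\in\mathcal Z(\mathfrak g)$. It follows that $\int u\,YW\ll\|\tau\|^{O_Y(1)}\|W\|$ for $W$ in the model of $\tau$. Now (b), (2.4) and Cauchy–Schwarz show that every derivative $Yf$ lies in $L^2(N\backslash G)$.

Let $\varpi$ be a bounded smooth truncation of a power of the norm. Write $Yf$ as in (a) and pair it with $\varpi^2\overline{Yf}$. Integration by parts and Cauchy–Schwarz bound $\|\varpi Yf\|_2$ independently of the truncation. Sobolev's inequality then gives $f\in\mathscr S$. ∎

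### 2.4. The integral kernel

For $f\in\mathscr S$ and $z\in\mathbb R$, put $f_z(\mathbf g)=e(\pm z\mathbf g_{31})f(\mathbf g)$. This lies in $\mathscr S$. The sign is fixed in the next proof. We write
$$k(\tau)=\hat f(\tau[-\tfrac12]),\qquad k^z(\tau)=\omega_\tau(z)k(\tau),\qquad \mathcal Tk(F)=\int k(\tau)\,\gamma(\tfrac12,F\times\tilde\tau)^{-1}\,d\tau .$$
If $F$ is not unitary, we twist the contour by a negative power of $|\det|$ until it lies to the left of all poles. This defines $\mathcal Tk$ as an entire function of the parameters of $F$.

**Lemma 2.3.** *For $z\ne0$ we have $\hat f_z(F)=|z|^{-3/2}\omega_F(z)^{-1}\,\mathcal Tk^z(F)$.*

*Proof.* Let $F$ be unitary and generic, and let $W$ be one of its Whittaker functions. Put $f^\tau=(f|\det|^{-1/2})_\tau$, so that $f^\tau(1)=k(\tau)$. For a Schwartz function $\phi$ on $\mathbb R^3$, (2.4) gives
$$\int_{N\backslash G}f(\mathbf g)W(\mathbf g)\,\phi(\text{last row of }\mathbf g)\,d\mathbf g=\int\Psi(\tfrac12,f^\tau,W,\phi)\,d\tau ,$$
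where $\Psi$ is the local Rankin–Selberg integral. This integral and its dual converge absolutely at $\frac12$, uniformly in $\tau$, because the exponents of $F$ are less than $\frac12$.

Apply the local functional equation [Ja1]. Let $\phi$ tend to $e(\pm zx_1)$, with the sign chosen so that $\hat\phi$ is an approximate identity at $(z,0,0)$. The dual integral concentrates on matrices with that last row. These are $z\,w_0\,{}^tp^{-1}$ with $p\in \mathrm P$, where $w_0$ is the long Weyl element. With compatible Haar measures we obtain
$$\int_{N\backslash G}f_zW=|z|^{-3/2}\int\frac{\omega_\tau(z)}{\omega_F(z)}\,\gamma(\tfrac12,F\times\tilde\tau)^{-1}\int_{N\backslash \mathrm P}f^\tau W|\det|^{1/2}\ d\tau .$$
Since $W|_{\mathrm P}$ is arbitrary, this determines $(f_z)_F$ on $\mathrm P$. Evaluating at $1$ gives the formula. For $F[s]$, apply it to $f|\det|^s$. ∎

Since $f=(f_1)_{-1}$, the lemma extends $k$ to an entire function of three characters. Let $\mathsf S_j$ replace $\chi_j$ by $x\chi_j$, and define
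$$\mathcal Q(x)=A_\tau(x)+\sum_{j=1}^3\prod_{i\ne j}\frac{x-\nu_i}{\nu_j-\nu_i}\,\mathsf S_j=x^3+\mathcal Q_1x^2+\mathcal Q_2x+\mathcal Q_3 ,$$
where the $\nu_j$ are the parameters of $\tau$.

**Lemma 2.4.** *The function $\mathcal Q(x)k$ also comes from an element of $\mathscr S$, and*
$$\mathcal T(\mathcal Q(x)k)(F)=A_{F[1/2]}(x)\,\mathcal Tk(F).$$

*Proof.* Lemma 2.3 with $z=-1$ gives
$$k(\tau)=\int\hat f_1(F)\,\omega_F(-1)\omega_\tau(-1)\,\gamma(0,\tau\times\widetilde{F[\tfrac12]})^{-1}\,d_{\rm Pl}F,$$
over a sufficiently twisted tempered contour. By (2.1), $\mathsf S_j$ multiplies the integrand by $A_{F[1/2]}(\nu_j)$. By Lagrange interpolation, $\mathcal Q(x)$ multiplies it by $A_{F[1/2]}(x)$. This is the eigenvalue of some $Y\in\mathcal Z(\mathfrak g)$. So $\mathcal Q(x)k$ comes from $(Yf_1)_{-1}$, and Lemma 2.3 with $z=1$ gives the claim. ∎

### 2.5. The Kuznetsov formula

For a weight $k$ as in §2.4 and $z,r\neq0$, put
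$$J(z,r)=\mathcal D_+\big(\omega_F(z)^{-1}\mathcal Tk^r(F)\big).$$

**Lemma 2.5.** *If $z'-z\in\mathbb Z$ and $z'\neq0$, then*
$$J(z,r)=|z/z'|^{3/2}J(z',rz'/z). \tag{2.5}$$
*Moreover,*
$$J(1,r)=\mathcal D_+\big(k^r(F[\tfrac12])\big). \tag{2.6}$$

*Proof.* The Dirichlet coefficient $\lambda_{F\times\Sigma}(n)$ is a symmetric polynomial in the Satake parameters of $F$. It is therefore the eigenvalue of a Hecke operator $t_n$ supported on integral matrices.

Let $f$ be the $N$-average of a Schwartz function $\phi$. The Kuznetsov formula states that $\int\lambda_{F\times\Sigma}(n)\hat f(F)\,dF$ is a constant multiple of
$$\iint_{(N(\mathbb Z)\backslash N)^2}\ \sum_{\mathbf g\in M_3(\mathbb Z)}t_n(\mathbf g)\,\phi(n_1^{-1}\mathbf gn_2)\,\psi(n_1^{-1}n_2)\,dn_1\,dn_2 .$$
It follows from Langlands' spectral decomposition and the Rankin–Selberg formula for the norms of cusp forms and Eisenstein series; see [BCZ, §8.1] for the latter.

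The $(3,1)$ entry of $n_1^{-1}\mathbf gn_2$ is the integer $\mathbf g_{31}$. Hence the expression is the same for $f$ and $f_1$. Apply this to $f|\det|^2$, multiply by $n^{-5/2}$ and sum over $n$. This shows that $\mathcal D_+(\hat f_z)$ has period $1$ in $z$.

Now use Lemma 2.3 with $k^{r/z}$ in place of $k$. The case $z=1$, $z'=0$ gives (2.6). ∎

### 2.6. The weight functions

Let $\mathcal B(\beta)$ denote a region
$$|p_1|\ll\beta T,\qquad|p_2|\ll\beta T^2,\qquad|p_3|\asymp\beta T^3 ,$$
with fixed implied constants that may change from line to line. We always have $\beta\ll1$. If $A=(A_1,A_2,A_3)\in\mathcal B(\beta)$ and $\beta\ge1/T$, then all $|\nu_j|\asymp\beta^{1/3}T$. For $p\in\mathcal B(\beta)$ write
$$p_1y^2+p_2y+p_3=p_3\exp\big(\lambda_1y+\lambda_2y^2+O(y^3)\big),\qquad\lambda_j\ll T^{-j}.$$

Let $H_1$ be $H$ or $H^{20}$. For the parameters of $\tau$ put
$$s_j=\sum_i\nu_i^j,\qquad x_j=\frac{s_j}{H_1T^{j-1}},\qquad v=\max_j|x_j|^{1/j}.$$
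Then $\|\tau\|\ll(H_1T^2)^{1/3}(1+v)$. Define
$$E_p(\tau)=\omega_\tau(p_3)\,e\big(\tfrac12\lambda_1s_2+\tfrac13\lambda_2s_3\big),\qquad\kappa=e^{-x_1^{12}-x_2^6-x_3^4},\qquad k_p=E_p\,\kappa .$$
Note that $k_p^r=k_{rp}$.

Call an entire function of $s$ *tame* if, for some $c'>0$ and every $B$, it is $O_B(e^{-c'v^{12}})$ at all points obtained from a real point with that value of $v$ by changing each $x_j$ by at most $B(1+v)^{j-1}$. The function $\kappa$ is tame, and a bounded change of $\nu$ is a change of this kind. Hence, within bounded distance of triples stable under conjugation,
$$k_p(\tau)\ll|\omega_\tau(p_3)|\,e^{-c'v^{12}}. \tag{2.7}$$
In particular Lemma 2.2 applies to $k_p(F[\frac12])$ and to integrals of it over $p$.

**Lemma 2.6.** *Let $p\in\mathcal B(\beta)$ with $\beta\ge H_1^2/T$, and let $F$ have bounded exponents. Then $\mathcal Tk_p(F)$ is negligible unless $|A_j-p_j|\le\beta T^jH_1^{-1/2}$ for $j=1,2,3$.*

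*Proof.* Let $V$ be tame. Put $d_j(y)=(y+\frac1{2\pi i})^j-y^j$. We have
$$\mathcal Q(x)(E_pV)=E_p\cdot\big(A_\tau(x)V+I(x)\big),$$
where $I$ is the quadratic polynomial interpolating
$$\Gamma(y)=p_3\exp\Big(\lambda_1y+\lambda_2y^2+O\Big(\frac{T+|y|}{T^2}\Big)\Big)\,V(s+d(y))$$
at $y=\nu_1,\nu_2,\nu_3$. We use Hermite's formula
$$I(x)=\frac1{2\pi i}\oint\frac{\Gamma(y)}{A_\tau(y)}\,\frac{A_\tau(y)-A_\tau(x)}{y-x}\,dy$$
on the circle $|y|=T(1+v)$.

The coefficients of $A_\tau$ satisfy $A_j(\tau)\ll H_1T^{j-1}(1+v)^j$. So replacing $A_\tau(y)$ by $y^3$, which replaces $I$ by the Taylor polynomial of $\Gamma$, costs a relative error $O(H_1/T)$. On the disc, $d(y)$ changes $x_j$ by $O((1+v)^{j-1}/H_1)$. So replacing $V(s+d(y))$ by $V(s)$ costs $H_1^{-1}$ times a tame function. The exponential is $\exp(O(1+v^2))$, which does not affect tameness.

After these replacements $I(x)$ is $(p_1x^2+p_2x+p_3)V$, with relative error $O(1/T)$. Therefore
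$$(\mathcal Q_j-p_j)(E_pV)=\big(H_1T^{j-1}+\beta T^j/H_1\big)E_pV'$$
with $V'$ tame. Iterate this $K$ times and use Lemma 2.4. Since $\beta\geq H_1^2/T$, we get
$$|A_j(F[\tfrac12])-p_j|^K\,|\mathcal Tk_p(F)|\ll_K(T\|F\|)^{O(1)}(\beta T^j/H_1)^K ,$$
where the $O(1)$ does not depend on $K$. The lemma follows. ∎

**Lemma 2.7.** *Let $F$ be unitary with $A\in\mathcal B(\beta)$ and $\beta\ge1/H$. Let $\tau$ be induced from a bounded number $d$ of characters, with $\|\tau\|\le T^{0.67}$. Then*
$$\gamma(\tfrac12,F\times\tilde\tau)=\gamma(F)^dE_A(\tau)\big(1+O(T^{-1/4})\big).$$

*Proof.* Put $R=\beta^{1/3}T$. Let $\chi$ have parameters $(\nu,\delta')$ with $|\nu|\le T^{0.67}$. Apply Stirling's formula to each character or discrete series in $F$. It shows that $\gamma(\frac12,F\times\chi^{-1})$ depends on $\delta'$ through the factor $\operatorname{sgn}(A_3)^{\delta'}$, up to an exponentially small error. It also shows that the logarithmic derivative in $\nu$ is
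$$2\pi i\log\big(A_F(\nu)\operatorname{sgn}A_3\big)+O(1/R).$$
Integrating from $0$ to $\nu$ gives the case $d=1$, with error $O(|\nu|/R+|\nu|^4/R^3)$. Multiply over the characters. ∎

For a smooth function $a$ supported in $\mathcal B(1)$, with $|a|\ll1$, put
$$k[a]=c_0\int a(p)\,k_p\,\frac{dp}{|p_3|^3}.$$
We measure derivatives of $a$ in the variables $p_j/T^j$. We call $a$ *regular* if its derivatives of order $j$ are $O_j(T^{j\varepsilon})$.

**Lemma 2.8.** *There is an absolute constant $c_0>0$ such that the following holds. If $a$ has Lipschitz constant $B\ge1$, if $1/H\le r\ll1$, and if $F$ is unitary, then*
$$\mathcal Tk[a]^r(F)=\gamma(F)^{-3}a(A/r)+O(B/H_1).$$
*If $a$ is regular, then $\int|k[a]|\,d\tau\ll T^\varepsilon$, and $k[a]$ is negligible on tempered $\tau$ unless $|s_1|\le T^\varepsilon$.*

*Proof.* Let $V$ be a function of $s\in\mathbb R^3$ such that $V$ and $T^{j-1}\partial_jV$ are $O(T^\varepsilon(1+v)^{-20})$. We claim that
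$$\int V\,d\tau=c_1\int_{\mathbb R^3} V\,ds+O(T^{11/4}),\qquad\int V\,\omega_\tau(-1)\,d\tau=0, \tag{2.8}$$
with an absolute $c_1>0$.

The second identity follows by twisting with $\operatorname{sgn}\circ\det$. For the first, the region where all $\nu_j$ are real contributes $O(H_1^4T^{5/2})$ to both sides. The other tempered representations have $\nu=(t+iy,t-iy,t')$ with $4\pi y\in\mathbb N$. Their Plancherel density is a constant times $y((t-t')^2+y^2)$, which is also a constant times the Jacobian of $s$. Replacing the sum over $y$ by an integral costs $O(H_1^5T^{8/3})$. This proves (2.8).

In the coordinates $\lambda(p)=(\log|p_3|,\lambda_1/2,\lambda_2/3)$ we have $dp/|p_3|^3=6\,d\lambda$, and the support of $a$ has measure $O(T^{-3})$. By Lemma 2.6 we may assume $A\in\mathcal B(r)$. Lemma 2.7 and (2.8) give
$$\gamma(F)^3\,\mathcal Tk[a]^r(F)=6c_0c_1\int_{p_3A_3>0}a(p/r)\,\hat\kappa\big(\lambda(A)-\lambda(p)\big)\,d\lambda+O(T^{-1/5}).$$
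Here $\hat\kappa$ has integral $1$ and is an approximate identity at relative scale $1/H_1$. Take $c_0=1/(6c_1)$.

For the last assertions, $k[a]/\kappa$ is a Fourier transform in $\lambda$ for each sign of $p_3$. It is $O(T^{-3})$, and for regular $a$ it decays rapidly once some $|s_j|>T^{j-1+\varepsilon}$. Apply (2.8) to a majorant. ∎

## 3. Proof of Theorem 2

From now on $\varphi(p_2,p_3)$ is a regular function supported in $|p_2|\ll T^2$, $|p_3|\asymp T^3$. Fix a non-negative $U\in C_c^\infty(\mathbb R)$ with $U=1$ on $[-1,1]$. Put
$$\mathcal L(F)=L(\tfrac12,F\times\sigma_1)\overline{L(\tfrac12,F\times\sigma_2)},\qquad Z_\Sigma(F)=\gamma(F)^{-3}L(\tfrac12,F\times\Sigma).$$
Then $|Z_\Sigma|=|\mathcal L|$. For $A\in\mathcal B(\beta)$ with $\beta\ge1/H$, the functional equation and Lemma 2.7 give
$$\mathcal L(F)=|A_3|^{\alpha(\sigma_2)}Z_\Sigma(F)\big(1+O(T^{-1/4})\big), \tag{3.1}$$
$$Z_\Sigma(\tilde F)=|A_3|^{-\alpha(\Sigma)}Z_{\tilde\Sigma}(F)\big(1+O(T^{-1/4})\big). \tag{3.2}$$

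For a function $\Phi(z,p_2,p_3)$ with $z>0$, and for coprime $\ell,q\ge1$, define
$$\mathcal M(\Phi)=\int_{\mathscr A_3}Z_\Sigma(F)\int_0^\infty\Phi(z,A_2,A_3)\,e(A_1\log z)\,\frac{dz}z\,dF,$$
$$\mathfrak m(\ell/q;\Phi)=c_0\sum_{\deg\Sigma_S=3}\xi_S\,\ell^{-\frac32+\alpha_S}q^{-\frac32-\alpha_{S^c}}\iint\Phi(\ell/q,p_2,p_3)\,|p_3|^{-\alpha_S}\,dp_2\,dp_3 .$$
The main step is the following.

**Proposition 1.** *Let $Y>0$. Let $w$ be supported in $[Y,4Y]$, with $(z\partial_z)^jw\ll_j1$, and let $\Phi=w(z)\varphi(p_2,p_3)$. Then*
$$\mathcal M(\Phi)=\sum_{(\ell,q)=1}\mathfrak m(\ell/q;\Phi)+O\big(T^{5+\varepsilon}H^{-1/600}\big).$$

We prove it in §3.1 and deduce the theorem in §3.2.

### 3.1. Proof of Proposition 1

Call $\theta\ge5$ *admissible* if there is $\eta>0$ such that
$$\int_{A\in\mathcal B(1),\ |A_1|\le\Delta}|L(\tfrac12,F\times\sigma)|^2\,dF\ll\Delta T^\theta\qquad(\Delta\ge1)$$
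for every level one $\sigma$ of degree $3$ with shifts at most $T^\eta$. The implied constant may depend on the cuspidal constituents of $\sigma$ and on the constants in $\mathcal B(1)$. By (2.3) and convexity, $20$ is admissible.

Fix an admissible $\theta$, and take $\varepsilon$ small in terms of it. Applying the definition with $\beta^{1/3}T$ in place of $T$ gives
$$\int_{A\in\mathcal B(\beta),\ |A_1|\le\Delta}|Z_\Sigma(F)|\,dF\ll\Delta\,\beta^{\theta/3}T^\theta\qquad(\beta\ge1/T). \tag{3.3}$$

#### 3.1.1. The main term

We first allow a long average over the central character.

**Lemma 3.1.** *Let $a$ be supported in $\mathcal B(1)$ and bounded, with Lipschitz constant $O(H^4)$. Let $1/H\le r\ll1$. Then*
$$\int Z_\Sigma(F)\,a(A/r)\,dF=c_0\sum_{\deg\Sigma_S=3}\xi_S\int a(p/r)|p_3|^{-\alpha_S}\,dp+O(T^{\theta+1}H^{-10}).$$

*Proof.* Take $H_1=H^{20}$ and $k=k[a]$. By Lemmas 2.6 and 2.8 and by (3.3), the left side equals $\mathcal D(\mathcal Tk^r)+O(T^{\theta+1}H^{-16})$.

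The polar terms $\mathcal P_d(\mathcal Tk^r)$ involve representations with a parameter of size $O(T^\varepsilon)$. They are negligible by Lemma 2.6. By (2.6), it remains to evaluate $\mathcal D_+(h)$ for $h(F)=k^r(F[\frac12])$. We apply Lemma 2.1 to this $h$. By (2.7),
$$h(F)\ll T^{-3}\,|\omega_{F[1/2]}(rT^3)|\,e^{-c'v^{12}}. \tag{3.4}$$
In particular we may assume $|A_j|\le T^{j-1+0.001}$.

*The term $\mathcal P_3$.* At $\tau=\tilde\Sigma_S[1]$ we have $k_p(\tau)=|p_3|^{3-\alpha_S}(1+O(T^\varepsilon/H_1))$. So $\mathcal P_3(h)$ is the stated main term, with error $O(T^{6+\varepsilon}/H_1)$.

*The term $\mathcal P_2$.* Here $h\ll T^{9/2+\varepsilon}$, and $F\in\mathscr A_1$ has parameter $O(T^{0.001})$. So $\mathcal P_2(h)\ll T^{4.6}$.

*The term $\mathcal P_1$.* Here $h\ll T^{3+\varepsilon}$, and $F\in\mathscr A_2$ has $\|F\|\ll T^{0.501}$. These $F$ have measure $O(T^{1.01})$. Convexity gives $L(\frac12,F\times\Sigma_{S^c})\ll T^{1.26}$. So $\mathcal P_1(h)\ll T^{5.3}$.

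*The term $\mathcal D(h)$.* Write $F=F_0[s]$, where $F_0$ has trivial central character and $s\in i\mathbb R$.

Suppose first that $|A_3(F_0)|\ge T^{1.51}$. Then $|A_2|\le|A_3|^{2/3}$, so $A$ lies in a region $\mathcal B(1)$ formed with $|A_3|^{1/3}\le T^{0.667}$ in place of $T$. By (3.4), $h\ll T^{3/2}$. Admissibility bounds this part by $T^{1.502+0.667\theta}\le T^\theta$.

For each remaining $F_0$, move $s$ to the line $\Re s=-2$. No pole is crossed. On this line $C(F)\ll T^{1.51}$, and the functional equation gives
$$L(\tfrac12+s,F_0\times\Sigma)\ll T^\varepsilon C(F)^{12}.$$
By (3.4), $h\ll H^5T^{-33/2}$. By (2.3), these $F_0$ have measure $O(T^{3.02})$. So this part is $O(T^{4.7})$. ∎

#### 3.1.2. The two transformations

A *packet* of type $(\beta,\Delta)$, with $\Delta\ge1$, is a function
$$\Phi(z,p_2,p_3)=w(z)\,\varphi\big(p_2/r(z),\,p_3/r(z)\big)$$
with the following properties.

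- The function $w$ is supported in an interval, contained in $|z|\ge1/T$, on which $\log|z|$ varies by $O(1/\Delta)$.
- We have $(z\partial_z)^jw\ll(T^\varepsilon\Delta)^j$ for all $j\geq 0$.
- On that interval, $|r|\asymp\beta$ and $(z\partial_z)^jr\ll\beta$.

The packet is *positive* if $z>0$ and $r>0$ on this interval. Take $H_1=H$ and $k=k[\varphi\,U(p_1/T)]$, and put
$$\mathcal J(\Phi)=\int w(z)\,J(z,r(z))\,\frac{dz}{|z|}.$$

**Lemma 3.2.** *(a) If $\beta\ge H^2/T$, then $\mathcal J(\Phi)\ll\beta^{\theta/3}T^{\theta+\varepsilon}$.*

*(b) If $\Phi$ is positive, $\beta\ge1/H$ and $\Delta\le T/H^2$, then $\mathcal J(\Phi)=\mathcal M(\Phi)+O(T^{\theta+\varepsilon}/H)$.*

*Proof.* We have $\mathcal J(\Phi)=\mathcal D_+(h)$, where
$$h(F)=\int k(\tau)\,\gamma(\tfrac12,F\times\tilde\tau)^{-1}\int w(z)\frac{\omega_\tau(r(z))}{\omega_F(z)}\frac{dz}{|z|}\,d\tau .$$
By Lemma 2.6, $h$ is negligible outside $\mathcal B(\beta)$. In particular the polar terms are negligible.

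For unitary $F$ the $\gamma$-factor has modulus $1$, and the inner integral is $O(1/\Delta)$. By Lemma 2.8 we may assume $|s_1(\tau)|\le T^\varepsilon$. Integration by parts then shows that the inner integral is negligible unless $|A_1|\le T^\varepsilon\Delta$. Since $\int|k|\,d\tau\ll T^\varepsilon$, part (a) follows from (3.3).

For (b), both $h$ and the weight in $\mathcal M(\Phi)$ are negligible unless $|A_1|\le T^\varepsilon\Delta$. In that range $U(A_1/rT)=1$. By Lemma 2.8, $\gamma(F)^3h(F)$ differs from the weight in $\mathcal M(\Phi)$ by $O(T^\varepsilon/(\Delta H))$. Apply (3.3) again. ∎

For an integer $b$, define the *translate* $\Phi'$ by
$$\Phi'(z',p)=|z/z'|^{1/2}\,\Phi(z,pz/z'),\qquad z=z'+b,$$
where $p=(p_2,p_3)$. It has the data $w'(z')=|z/z'|^{1/2}w(z)$ and $r'(z')=r(z)z'/z$. By (2.5),
$$\mathcal J(\Phi')=\mathcal J(\Phi). \tag{3.5}$$

Define the *inverse* of a positive packet by
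$$\Phi^\iota(z,p_2,p_3)=|p_3|^{-\alpha(\Sigma)}\Phi(1/z,p_2,-p_3).$$
Replace $F$ by $\tilde F$ and use (3.2) and (3.3). For $\beta\ge1/H$ and $\Delta\le T/H^2$ this gives
$$\mathcal M_\Sigma(\Phi)=\mathcal M_{\tilde\Sigma}(\Phi^\iota)+O(T^{\theta-1/4+\varepsilon}). \tag{3.6}$$

The expected main terms obey both laws exactly:
$$\mathfrak m_\Sigma(\ell/q;\Phi)=\mathfrak m_\Sigma(\ell/q-b;\Phi')=\mathfrak m_{\tilde\Sigma}(q/\ell;\Phi^\iota)\qquad(\ell/q>b). \tag{3.7}$$
For the first equality, put $\ell'=\ell-bq$. Rescaling $p$ produces the factor $(\ell/\ell')^{-3/2+\alpha_S}$, which turns $\ell'^{-3/2+\alpha_S}$ into $\ell^{-3/2+\alpha_S}$. For the second, replace $S$ by $S^c$.

#### 3.1.3. Contribution of $z$ near $1$

**Lemma 3.3.** *Let $\Phi$ be a positive packet with $\beta\ge1/H$ and $\Delta\le T/H^3$. Suppose it is supported where $\frac13\le z\le3$ and $|z-1|\le D_0$. Then*
$$\mathcal M(\Phi)=\mathfrak m(1;\Phi)+O\Big(T^{\theta+\varepsilon}\big(H^{-1}+\beta^{5/3}D_0^{7/6}\big)\Big).$$

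*Proof.* By Lemma 3.2(b) we may consider $\mathcal J(\Phi)$. Split $w$ smoothly into a piece $w_0$ on $|z-1|\ll H^3/T$, and pieces on $\pm(z-1)\asymp D$ for dyadic $H^3/T\le D\ll D_0$.

Translate a dyadic piece by $b=1$. It becomes $D^{-1/2}$ times a packet of type $(\beta D,\max(1,D\Delta))$. By (3.5) and Lemma 3.2(a), it contributes
$$\ll D^{-1/2}(\beta D)^{\theta/3}T^{\theta+\varepsilon}.$$
The sum of these bounds is acceptable.

The piece $w_0$ gives a packet of type $(\beta,T/H^3)$. Use Lemma 3.2(b) to return to $\mathcal M$. Then replace $r(z)$ by $r(1)$, at a cost $O(T^{\theta-1+\varepsilon}H^6)$. The resulting weight is
$$\varphi\big(A_2/r(1),A_3/r(1)\big)\int w_0(z)\,e(A_1\log z)\,\frac{dz}z .$$
We may insert the factor $U(A_1/(r(1)T))$ with negligible error. The weight is then $H^3/T$ times a function to which Lemma 3.1 applies. The integral over $p_1$ in that lemma gives $w_0(1)=w(1)$ by Fourier inversion. So we obtain $\mathfrak m(1;\Phi)+O(T^\theta H^{-7})$. ∎

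#### 3.1.4. The upper bound

**Lemma 3.4.** *Every $\theta>5$ is admissible.*

*Proof.* Let $\theta$ be admissible, and let $\eta>0$ satisfy $T^\eta\le H^{1/2}$. Take $\Sigma=\sigma\boxplus\sigma$ and $\varphi=|p_3|^{\alpha(\sigma)}\varphi_0$, where $\varphi_0\ge0$ majorises the region in question. By (3.1),
$$\Re(Z_\Sigma\varphi)\ge\tfrac12|L(\tfrac12,F\times\sigma)|^2\varphi_0\qquad\text{on }\mathcal B(1).$$

Let $T^\eta\le\Delta\le T/H^3$. Choose $w$ supported in $|\log z|\ll1/\Delta$ whose Fourier transform in $\log z$ is non-negative, and is $\gg1/\Delta$ on $[-\Delta,\Delta]$. We have $\mathfrak m(1;\Phi)\ll T^{5+\varepsilon}$, so Lemma 3.3 with $r=1$ gives
$$\frac1\Delta\int_{A\in\mathcal B(1),\ |A_1|\le\Delta}|L(\tfrac12,F\times\sigma)|^2\,dF\ll T^{5+\varepsilon}+T^{\theta+\varepsilon}\big(H^{-1}+\Delta^{-7/6}\big).$$
For $T/H^3\le\Delta\ll T$, Lemma 3.1 with $a=\varphi\,U(p_1/\Delta)$ gives the bound $T^{5+\varepsilon}+T^\theta H^{-7}$. Larger $\Delta$ add nothing. For $\Delta<T^\eta$, enlarge $\Delta$ to $T^\eta$, which loses a factor of at most $T^\eta$.

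Hence $\max(5+2\eta,\theta-\eta/7)$ is admissible. Iterating from $\theta=20$ shows that $5+2\eta$ is admissible. ∎

From now on we take $\theta=5+\varepsilon$ and $Q=\lfloor H^{1/100}\rfloor$. Let $\Phi$ be as in Proposition 1. Then
$$\mathfrak m(\ell/q;\Phi)\ll T^{5+\varepsilon}(\ell q)^{-3/2}. \tag{3.8}$$
By (3.6) and (3.7), we may assume $Y\ge\frac12$. (The proof of (3.6) does not use the condition $|z|\geq 1/T$.)

#### 3.1.5. Contribution of large $z$

Suppose $Y\ge Q$. Split $\Phi$ into $O(Q)$ packets of type $(1,Q)$, and pass to $\mathcal J$ by Lemma 3.2(b). Translate each packet by an integer so that $z'\asymp Y/Q$. It becomes $Q^{1/2}$ times a packet of type $(1/Q,1)$. Lemma 3.2(a) gives
$$\mathcal M(\Phi)\ll Q\cdot Q^{1/2-5/3}\,T^{5+\varepsilon}=Q^{-1/6}T^{5+\varepsilon}.$$
By (3.8), the main terms are $O(Q^{-1/2}T^{5+\varepsilon})$. This proves Proposition 1 in this range.

#### 3.1.6. Contribution of the Farey arcs

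Suppose $\frac12\le Y<Q$. Split $\Phi$ smoothly into $O(Q^3)$ packets $\Phi_I$, supported on intervals $I$ of length $1/(10Q^2)$. Use the Farey dissection of order $Q$ by mediants. To each $I$ attach a fraction $\ell/q$ whose arc meets $I$. Then $|z-\ell/q|\ll1/(qQ)$ on $I$, and each fraction is attached to $O(Q/q)$ intervals.

By Euclid's algorithm there is a composition $\mathsf g$ of $O(Q)$ maps $z\mapsto z+1$ and $O(\log Q)$ maps $z\mapsto1/z$ with $\mathsf g(1)=\ell/q$. It has the form
$$\mathsf g(z)=\frac{\ell_2z+\ell_1}{q_2z+q_1},\qquad\ell_1+\ell_2=\ell,\quad q_1+q_2=q,$$
with non-negative integer entries and determinant $\pm1$.

The points $\mathsf g(\frac12)$ and $\mathsf g(2)$ are the mediants of $\ell/q$ with $\ell_1/q_1$ and $\ell_2/q_2$. So the arc of $\ell/q$ lies in $\mathsf g([\frac12,2])$. The intervals $\mathsf g([\frac13,\frac12])$ and $\mathsf g([2,3])$ have length at least $1/(6Q^2)$. Hence $I\subset\mathsf g([\frac13,3])$.

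Undo these maps one at a time, using (3.5) with Lemma 3.2(b) for the translations and (3.6) for the inversions. Suppose the part undone so far is $(\ell_2'z+\ell_1')/(q_2'z+q_1')$. By induction, the current function is a positive packet, multiplied by a constant of size $r^{-1/2}$, with
$$r(z)=\frac z{(\ell_2'z+\ell_1')(q_2'z+q_1')}.$$
The inversions also contribute $O(\log Q)$ factors of the form $r^{\pm\alpha(\Sigma)}$. These have modulus $1$ and satisfy the required derivative bounds, since all the linear forms have non-negative coefficients.

At every stage $\beta\gg Q^{-3}$ and $\Delta\ll Q^3$. So the total error from all steps and all intervals is
$$\ll Q^{3}\cdot Q\cdot Q^{3/2}\,T^{5+\varepsilon}H^{-1}\ll T^{5+\varepsilon}H^{-1/2}.$$

At the end we have $(\ell q)^{1/2}$ times a packet with $\beta\asymp1/(\ell q)$. It is supported where $z\in[\frac13,3]$ and $|z-1|\ll q/Q$. Apply Lemma 3.3, and use (3.7) to identify its main term. Apart from errors of the kind just counted, we get
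$$\mathcal M(\Phi_I)=\mathfrak m(\ell/q;\Phi_I)+O\big(T^{5+\varepsilon}(\ell Q)^{-7/6}\big).$$
These errors sum to
$$\ll T^{5+\varepsilon}\sum_{q\le Q}\ \sum_{\ell\ge q/3}\frac Qq\,(\ell Q)^{-7/6}\ll T^{5+\varepsilon}Q^{-1/6}.$$

An interval containing a fraction $\ell/q$ with $q\le Q$ lies inside the arc of that fraction. So the main terms add up to $\sum_{q\le Q}\mathfrak m(\ell/q;\Phi)$. By (3.8), the terms with $q>Q$ contribute $O(T^{5+\varepsilon}/Q)$. This proves Proposition 1. ∎

### 3.2. Completion of the proof

Apply Proposition 1 to the $O(T^\varepsilon)$ dyadic pieces of
$$U(T^{-\varepsilon}\log z)\,|p_3|^{\alpha(\sigma_2)}\varphi(p_2,p_3).$$
We have
$$\sum_{(\ell,q)=1}\ell^{-s}q^{-s'}=\frac{\zeta(s)\zeta(s')}{\zeta(s+s')}.$$
Using (3.1) and (3.3), we obtain
$$\int\mathcal L(F)\,\varphi(A_2,A_3)\,T^\varepsilon\hat U(T^\varepsilon A_1)\,dF=c_0\iint\varphi\,P(|p_3|)\,dp_2\,dp_3+O\big(T^{5+\varepsilon}H^{-1/600}\big). \tag{3.9}$$
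It remains to separate the three parts of the spectrum.

#### 3.2.1. Contribution of the cusp forms

Write $F=F_0[it]$ with $F_0\in\mathcal F$, so that $dt/2\pi=|dA_1|/3$. For $|t|\le1$, all $t$-derivatives of $\mathcal L(F)\varphi(A_2,A_3)$ are $O(T^{O(1)})$, with an exponent independent of the order, by Cauchy's formula. The kernel in (3.9) has integral $1$ and vanishing moments, and it is concentrated on $|A_1|\ll T^{-\varepsilon}$. Up to a negligible error, the cusp forms therefore contribute
$$\frac13\sum_{F_0\in\mathcal F}\frac{\mathcal L(F_0)\,\varphi(A_2,A_3)}{L(1,F_0,\mathrm{Ad})}.$$

#### 3.2.2. Contribution of the minimal Eisenstein series

The kernel has bounded $L^1$-norm, so we may fix $A_1$ with $|A_1|\le1$. By Cauchy–Schwarz we may take $\sigma_1=\sigma_2=\sigma$.

The approximate functional equation and the mean value theorem for Dirichlet polynomials give
$$\int_{|t|\asymp T}|L(\tfrac12+it,\sigma)|^2\,dt\ll T^{3/2+\varepsilon}. \tag{3.10}$$
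The integrand in (3.9) is a product of three such squares, with two free variables. Bound one square by convexity and the other two by (3.10). The total is $O(T^{9/2+\varepsilon})$.

#### 3.2.3. Contribution of the maximal Eisenstein series

Here $F=\rho[it]\boxplus|\cdot|^{it'}$, with $\|\rho\|\ll T$, $|t'|\asymp T$ and $2t+t'$ fixed. For each $t$, the function $L(\frac12+it,\rho\times\sigma)$ has an approximate functional equation of length $T^{3+\varepsilon}$. The spectral large sieve for Maass and holomorphic forms [DI, Theorem 2] gives
$$\sum_\rho|L(\tfrac12+it,\rho\times\sigma)|^2\ll T^\varepsilon(T^2+T^3).$$
Integrating over $t'$ by (3.10) gives $O(T^{9/2+\varepsilon})$.

Inserting these three results in (3.9) proves Theorem 2, with $c=3c_0$. ∎

## 4. Proofs of Theorem 1 and Corollary 1

*Proof of Theorem 1.* Take $\sigma_1=\boxplus_{i=1}^3|\cdot|^{\alpha_i}$ and $\sigma_2=\boxplus_{i=1}^3|\cdot|^{-\beta_i}$. Then
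$$\mathcal L(F)=\prod_{i=1}^3L(\tfrac12+\alpha_i,F)\,L(\tfrac12+\beta_i,\tilde F),$$
and $P(X)$ is the sum of twenty terms in the recipe of [CFKRS]. At zero shifts it is a polynomial $P_3(\log X)$ of degree $9$. The standard evaluation of such sums [CFKRS] gives the leading coefficient $42/9!$ times $\zeta(3/2)^2/\zeta(3)$.

For $m<3$, choose $w\in C_c^\infty(\frac12,2)$ with $w(1)=1$. Its Mellin transform satisfies
$$\frac1{2\pi i}\int_{(0)} L(\tfrac12+\alpha,F)\,\tilde w(\alpha)\,d\alpha=1 .$$
Integrate Theorem 2 in this way over all $\alpha_i,\beta_i$ with $i>m$. The range where a shift exceeds $T^\delta$ is negligible.

In the main term, move these variables to small distinct positive real parts. The terms whose power of $X$ involves one of them save a power of $T$. In the other terms, each zeta factor containing one of them is an absolutely convergent Dirichlet series in those variables. The integration replaces each such factor by $1$. What remains is the recipe for the $2m$-th moment, with arithmetic factor $1$. This gives $P_0$, $P_1$ and $P_2$.

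Finally, at zero shifts the summands are non-negative. We may therefore bound the indicator function of $\Omega$ above and below by smooth functions with transition width $T^{-\delta}$. After decreasing $\delta$, this gives Theorem 1. ∎

*Proof of Corollary 1.* Put $\sigma_1=g\boxplus1$ and $a_3=\zeta(3/2)^2/\zeta(3)$. Take $\varphi\ge0$, not identically zero.

If $g'\ne g$ is a form on $GL(2)$, take $\sigma_2=g'\boxplus1$. There are four sets $S$, and
$$P(X)=2a_3\,L(1,g)L(1,g')L(1,g\times g')\log X+O(1).$$
If $g'=g$, the same choice gives the second moment of $L(\frac12,F)L(\frac12,F\times g)$, with
$$P(X)=2a_3\,L(1,g)^2L(1,g,\mathrm{Ad})\log^2X+O(\log X).$$
If $g'\in\mathcal F$ is self-dual, take $\sigma_2=g'$. There are two sets $S$, and
$$P(X)=2a_3\,L(1,g')L(1,g\times g').$$
All these values at $s=1$ are non-zero. In each case the sum in Theorem 2 is therefore non-zero for all large $T$, which proves the corollary. ∎
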